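\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bj}{\mathbf j}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
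\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Tid}{T_{\mathrm{id}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Einstein metrics with prescribed hydrodynamic limit]{Lorentzian Einstein metrics\\ with prescribed hydrodynamic limit}
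\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the fluid/gravity correspondence for real analytic flows, locally in the time of the fluid, in every space-time dimension $n+1\geq4$. More precisely, we take any analytic initial datum for the relativistic Euler equations of a conformal fluid on a flat torus, with no symmetry and no restriction on its size, and stretch it to wavelength $1/\ep$. We show that all analytic gravitational data that lie within a fixed distance of the corresponding family of boosted black branes evolve into exact solutions of $\Ric(g)=-ng$ with flat conformal infinity. These solutions exist for a time of order $1/\ep$ and are regular from infinity to a spacelike hypersurface of trapped surfaces. After an exponentially decaying initial layer, their boundary stress tensor converges to that of the Euler flow at rate $\ep$, satisfies the Navier--Stokes constitutive relation with viscosity to entropy ratio $1/4\pi$ up to $O(\ep^2)$, and admits the gradient expansion of Bhattacharyya, Hubeny, Minwalla and Rangamani as an asymptotic expansion to all orders.
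\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S.intro}

The purpose of this paper is to derive the equations of relativistic fluid mechanics in $n\geq3$ space-time dimensions from the $(n+1)$-dimensional Einstein equations
\begin{equation}\label{Einstein}
\Ric(g)=-ng\,.
\end{equation}
The fluid/gravity correspondence of Bhattacharyya, Hubeny, Minwalla and Rangamani~\cite{BHMR} asserts that a planar black hole in anti-de Sitter (AdS) space, whose temperature and velocity vary over a long distance $1/\ep$, evolves like a viscous fluid on the conformal boundary. It rests on the construction of formal power series in~$\ep$ that solve~\eqref{Einstein}. The problem that we address is whether there are true solutions which exist for the time $1/\ep$ that the fluid needs to move, and which are described by these series.

To state the result, set $d:=n-1$. We say that a metric is in \emph{Bondi form} if
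\begin{equation}\label{Bondi}
g=\frac1{z^2}\Big[-e^{2\be}(V\,dt^2+2\,dt\,dz)+h_{ij}(dx^i-U^idt)(dx^j-U^jdt)\Big]\,,
\end{equation}
where $1\leq i,j\leq d$, the coefficients are smooth up to $z=0$, $\det h=1$, and $\be$, $U$, $V-1$ and $h-I$ are $O(z^n)$. The conformal infinity $\{z=0\}$ then carries the Minkowski metric~$\eta$, and the level sets of~$t$ are ingoing null hypersurfaces. We define $q=(m,p)$, a function of $(t,x)$, and a traceless symmetric matrix $H(t,x,z)$ by
\begin{equation}\label{qH}
V=1-\frac md\,z^n+O(z^{n+1})\,,\qquad U=\frac pn\,z^n+O(z^{n+1})\,,\qquad h=\exp(z^nH)\,.
\end{equation}
The values of $q$ and $H$ at $t=0$ are the free initial data for~\eqref{Einstein}. As we will recall in Section~\ref{S.reduced}, the boundary stress tensor of~$g$ is
\begin{equation}\label{stress}
T^{00}=m\,,\qquad T^{0i}=p_i\,,\qquad T^{ij}=\frac md\,\de_{ij}+nH_{ij}|_{z=0}\,.
\end{equation}

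An ideal conformal fluid with pressure $P>0$ and future unit velocity~$u$ has the stress tensor
\[
\Tid^{ab}:=P\,(\eta^{ab}+n\,u^au^b)\,,\qquad 0\leq a,b\leq d\,,
\]
and obeys the Euler equations $\pd_a\Tid^{ab}=0$. We label its states by the energy and momentum densities $q=(m,p)=(\Tid^{00},\Tid^{0i})$. Since $|p|^2=(m+P)(m-dP)$, these are analytic coordinates, which range over the cone $\cQ:=\{|p|<m\}$. To each $q\in\cQ$ there corresponds an explicit stationary solution $g_q$ in Bondi form with stress tensor $\Tid(q)$, the boosted black brane (Section~\ref{S.branes}). We denote its matrix $H$ by $H_q(z)$ and the position of its horizon by $z_h(q)$.

Any traceless symmetric tensor $T$ close to an ideal one has a unique future unit timelike eigenvector~$\tilde u$. We write its eigenvalue as $-d\tilde P$; then $(\tilde P,\tilde u)$ are the pressure and velocity in the Landau frame. The shear $\Sigma(\tilde u)$ is the symmetric traceless part of the projection of $\pd_a\tilde u_b$ orthogonally to~$\tilde u$. With $\TT^d:=\RR^d/\ZZ^d$, our main result is the following.

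\begin{theorem}\label{T.main}
Let $q_0:\TT^d\to\cQ$ be real analytic, let $Z>\max z_h(q_0)$, and let $\cU$ be a complex neighborhood of $\TT^d\times[0,Z]$. There are positive constants $\nu,c,\tau_0,\ep_0$ with the following property. Let $0<\ep\leq\ep_0$ and let $W_0(y,z)$ be a traceless symmetric matrix which is holomorphic on~$\cU$, real at real points, and bounded by~$\nu$. Then~\eqref{Einstein} has a solution $g$ in Bondi form on
\[
0\leq t\leq\tau_0/\ep\,,\qquad x\in\ep^{-1}\TT^d\,,\qquad 0<z\leq Z\,,
\]
with initial data $q=q_0(\ep x)$ and $H=H_{q_0(\ep x)}+W_0(\ep x,\cdot)$. In terms of the macroscopic variables $(\tau,y):=(\ep t,\ep x)$, it has these properties:
\begin{enumerate}
\item[(i)] The hypersurface $z=Z$ is spacelike and is foliated by trapped tori.

\item[(ii)] The Euler equations with datum $q_0$ have a smooth solution $q^E(\tau,y)$ on $[0,\tau_0]\times\TT^d$, and
\[
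|q-q^E|\leq C\ep\,,\qquad |z^2(g-g_{q^E})|+|T-\Tid(q^E)|\leq C(\ep+e^{-c\tau/\ep})\,.
\]

\item[(iii)] With the shear computed in the variables $(\tau,y)$,
\[
\big|T-\tilde P\,(\eta+n\,\tilde u\otimes\tilde u)+2\ep\,\tilde P^{d/n}\,\Sigma(\tilde u)\big|\leq C(\ep^2+e^{-c\tau/\ep})\,.
\]

\item[(iv)] There are universal expressions $H_k[q]$, with $H_0[q]=H_q$, which are polynomials in the $y$-derivatives of~$q$ with $k$ derivatives in each term, such that for every~$N$
\[
\bigg|H-\sum_{k=0}^N\ep^kH_k[q]\bigg|\leq C_N(\ep^{N+1}+e^{-c\tau/\ep})\,.
\]
\end{enumerate}
The constants do not depend on $\ep$ or $W_0$, and bounds of the same form hold for all $y$-derivatives.
\end{theorem}

In~(ii) the metrics are compared through their components in the coordinates $(t,x,z)$. The matrix $H$ and the function~$q$ determine the whole metric by integration in~$z$, and we show in Proposition~\ref{P.formal} that the series in~(iv) is the fluid/gravity expansion, written in Bondi form. Hence Theorem~\ref{T.main} justifies this expansion to all orders. In our units the entropy density of the brane is $4\pi P^{d/n}$, so~(iii) gives the viscosity to entropy ratio $1/4\pi$ of Policastro, Son and Starinets~\cite{PSS} for exact solutions of the nonlinear equations. Notice that $\nu$ does not depend on~$\ep$. The data are therefore not tuned to the expansion, and the solution reaches the hydrodynamic regime by itself.

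The theorem has two main limitations. The data must be analytic and close to local equilibrium, although $q_0$ may be far from constant and its speed may be arbitrarily close to that of light. Moreover, $\tau_0$ may be smaller than the lifespan of the Euler flow. In both respects the result is the analog for the Einstein equations of the theorems of Nishida~\cite{Nishida} and Ukai--Asano~\cite{UA} on the Boltzmann equation. We do not prove an analog of Caflisch's theorem~\cite{Caflisch}, which covers smooth flows for as long as they exist.

Let us describe what was known. The formal expansion was found in~\cite{BHMR} for $n=4$ and extended to other dimensions in~\cite{VR,HY,BLMMS}; see~\cite{HMR} for a review. One does not expect to obtain solutions by summing it, since computations at high order indicate that it diverges~\cite{HJW}. It has been compared with numerical solutions~\cite{CY,ACL} and with special exact ones, such as rotating black holes~\cite{BLMMS} and algebraically special metrics~\cite{BR}. On the rigorous side, local existence for~\eqref{Einstein} with prescribed conformal infinity is due to Friedrich~\cite{Friedrich} for $n=3$ and to Enciso and Kamran~\cite{EK} in general. These theorems give no control for times $t$ of order $1/\ep$. The nonlinear stability of the toroidal black hole has been studied within a symmetry class by Dunn and Warnick~\cite{DW}, and linear waves with data on a null hypersurface and at infinity by Wu and Zhang~\cite{WZ}. Without symmetry the long time behavior of AdS black holes is delicate, as the turbulent solutions found by Kehle and Moschidis~\cite{KM} in a scalar model illustrate. We know of no earlier proof that a general class of solutions to~\eqref{Einstein} has a fluid limit, even at leading order.

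Like Enciso and Kamran~\cite{EK}, we split the solution into an expansion and a remainder. They peel off from the metric a part that is computed order by order by inverting an ordinary differential operator in the defining function, and they control the rest in spaces adapted to the twisted derivatives $\pd_z+\al/z$ and to their inverses. In their work the expansion is in powers of~$z$ and the operator is the indicial one. Here we peel in powers of~$\ep$, with an operator that acts on the whole segment from infinity to the interior of the black hole. Integral operators like theirs also appear here, but we need different function spaces in order to reach times of order~$1/\ep$.

\section{Strategy of the proof}\label{S.strategy}

Three difficulties have to be overcome. The first one is the length of the time interval. A standard energy estimate allows errors to grow like $e^{C/\ep}$, which no finite number of terms of the expansion can compensate. We need a decay mechanism, and we need it around branes of every velocity, because no single inertial frame puts the whole fluid at rest.

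The second difficulty is that the equations are quasilinear and singular at $z=0$. We handle both features by taking $z$ in a thin complex neighborhood $\cD$ of $[0,Z]$. When they are traced to the past, outgoing light rays converge to the horizon, and $\cD$ can be chosen so that their flow maps $\overline\cD$ into~$\cD$. On holomorphic functions the evolution then behaves like a parabolic one: it is compact, and it gains a derivative. The compactness is the same phenomenon that Ruelle used for transfer operators~\cite{Ruelle}.

The third difficulty is that the equations in Bondi form are only weakly hyperbolic~\cite{GHZ}. They are of first order in~$t$ but contain two derivatives in~$x$, so the Cauchy--Kovalevskaya theorem does not apply. However, the additional derivative always comes with an integration in~$z$. We let the width of the domain of analyticity in~$x$ decrease with $|z|$, and then this integration makes up for the derivative.

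The argument is organized as follows.\smallskip

\noindent{\em Step 1: The reduced equations.} In Section~\ref{S.reduced} we write~\eqref{Einstein} as a conservation law for~$q$ coupled to an evolution equation for~$H$.\smallskip

\noindent{\em Step 2: Relaxation to a black brane.} In Section~\ref{S.branes} we prove that the linearization $L_q$ of the $x$-independent equation at $H_q$ generates an exponentially decaying semigroup, for every $q\in\cQ$.\smallskip

\noindent{\em Step 3: Peeling.} In Section~\ref{S.peeling} we construct the terms $H_k[q]$ by inverting~$L_q$, identify them with the fluid/gravity expansion and compute the viscosity.\smallskip

\noindent{\em Step 4: Uniform estimates.} In Sections~\ref{S.spaces}--\ref{S.linear} we introduce spaces in which the nonlinearity loses one derivative and the linear evolution gains it back, uniformly in~$\ep$.\smallskip

\noindent{\em Step 5: The solution and the remainder.} The solution is obtained by iteration in Section~\ref{S.convergence}, and it is compared with the expansion in Section~\ref{S.limit}.\smallskip

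The formulas for the Ricci tensor are collected in Appendix~\ref{A.Ricci}.

\section{The reduced Einstein equations}\label{S.reduced}

The nested structure of the Einstein equations in null coordinates goes back to Bondi and Sachs~\cite{Bondi,Sachs}, and a variant of it underlies the numerical scheme of Chesler and Yaffe~\cite{CY}. We need a version that keeps track of the powers of~$z$.

Let $E:=\Ric(g)+ng$. A prime denotes $\pd_z$. Norms, traces, the connection $\nabla$ and the traceless part $(\cdot)^\circ$ refer to~$h$, and $\cL$ is the Lie derivative in the variables~$x$. We set
\begin{gather}
\phi:=\frac Vz+\frac2d\,\pd_iU^i\,,\qquad \Pi:=\pd_th+(\cL_Uh)^\circ-\frac V2h'\,,\qquad Q:=z^{-d}e^{-2\be}hU'\,,\label{defs}\\
\Theta:=\tfrac12\cL_{U'}h+\tfrac12e^{-2\be}\,hU'\otimes hU'-e^{2\be}\big(\Ric(h)-2\nabla^2\be-2\nabla\be\otimes\nabla\be\big)\,.\notag
\end{gather}
By Appendix~\ref{A.Ricci}, the equations $E_{zz}=E_{zi}=E_{ij}=0$ are equivalent to
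\begin{subequations}\label{main}
\begin{align}
\be'&=-\frac z{8d}|h'|^2\,,\label{main1}\\
Q_i'&=z^{-d}\Big(2\pd_i\be'+\frac{2d}z\pd_i\be-\nabla^jh'_{ij}\Big)\,,\label{main2}\\
\phi'-\frac dz\phi&=-\frac{ne^{2\be}}{z^2}+\frac{\tr\Theta}d\,,\label{main3}\\
\Pi'-\frac d{2z}\Pi-\frac12\big(h'h^{-1}\Pi+\Pi h^{-1}h'\big)&=-\frac d4\phi h'+\Theta^\circ\,.\label{main4}
\end{align}
\end{subequations}
To integrate them we use, for $a\geq1$, the operators
\begin{equation}\label{Ra}
R_af(z):=\int_0^1s^{a-1}f(sz)\,ds\,.
\end{equation}
In the notation of~\cite{EK}, $R_a=z^{-1}A_{a-1}$. On functions that are regular at $z=0$, $R_a$ is the inverse of $z\pd_z+a$, and
\[
R_az=zR_{a+1}\,,\qquad \pd_zR_a=R_{a+1}\pd_z\,,\qquad zR_1f=\int_0^zf\,.
\]

Let $\cE$ be the differential of the matrix exponential at $z^nH$, and put
\[
h_1:=z^{-d}h'=\cE(nH+zH')\,,\qquad \cB X:=\tfrac12(h_1h^{-1}X+Xh^{-1}h_1)\,.
\]
If we write $\phi=z^{-1}+z^d\hat\phi$ and $\Pi=z^d\hat\Pi$, then~\eqref{main} and the conditions at $z=0$ amount to
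\begin{subequations}\label{integral}
\begin{align}
\be&=-\frac{z^{2n}}{8d}R_{2n}|h_1|^2\,,\label{int1}\\
Q_i&=p_i+zR_1\big(2z^{-d}\pd_i\be'+2dz^{-n}\pd_i\be-\nabla^j(h_1)_{ij}\big)\,,\label{int2}\\
U&=z^nR_n(e^{2\be}h^{-1}Q)\,,\label{int3}\\
\hat\phi&=-\frac md+zR_1\Big(\frac{\tr\Theta}{dz^d}-\frac{n(e^{2\be}-1)}{z^{n+1}}\Big)\,,\qquad V=1+z^n\hat\phi-\frac{2z}d\pd_iU^i\,,\label{int4}\\
\hat\Pi&=R_{d/2}\Big(z^n\cB\hat\Pi-\frac d4(1+z^n\hat\phi)h_1+z^{1-d}\Theta^\circ\Big)\,.\label{int5}
\end{align}
\end{subequations}
The last one is a Volterra equation, so these formulas determine $\be,U,V,\Pi$ successively from $(q,H)$. The resulting $\Pi$ is traceless, because~\eqref{main4} gives $(\tr\Pi)'=\frac d{2z}\tr\Pi$ and $\Pi=O(z^d)$. The definition of~$\Pi$ now becomes an evolution equation:
\begin{equation}\label{evolH}
\pd_tH=\cF(q,H):=\cE^{-1}\Big[\frac1z\Big(\hat\Pi+\frac V2h_1\Big)-z^{-n}(\cL_Uh)^\circ\Big]\,.
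\end{equation}
Its right hand side is regular at $z=0$, since by~\eqref{int5}
\begin{equation}\label{cancel}
\hat\Pi+\tfrac12Vh_1=0\qquad\text{at }z=0\,.
\end{equation}
We couple~\eqref{evolH} to the equation $\pd_aT^{ab}=0$, which we write as
\begin{equation}\label{evolq}
\pd_tq+\Div_x\bj(q,H)=0\,.
\end{equation}
By~\eqref{stress}, the flux $\bj$ is a linear function of $q$ and $H|_{z=0}$.

\begin{proposition}\label{P.reduced}
A metric in Bondi form is Einstein if and only if it is given by~\eqref{integral} in terms of a solution $(q,H)$ of~\eqref{evolH} and~\eqref{evolq}.
\end{proposition}

\begin{proof}
We have to show that, if $E_{zz}=E_{zi}=E_{ij}=0$, then $E=0$ is equivalent to~\eqref{evolq}. In the coordinates $(t+z,x,z)$ we have
\[
z^2g=dz^2+\eta+z^n\Big(\frac md\,dt^2-\frac2n\,p_i\,dt\,dx^i+H_{ij}\,dx^idx^j\Big)+O(z^{n+1})\,.
\]
Hence the Fefferman--Graham coordinates $(X,\ze)$ associated with~$\eta$ (see~\cite{FG,GL}) satisfy $z=\ze(1-\frac m{2nd}\ze^n+O(\ze^{n+1}))$ and $X=(t+z,x)+O(z^{n+1})$, and
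\begin{equation}\label{FG}
\ze^2g=d\ze^2+\Big(\eta_{ab}+\frac{\ze^n}nT_{ab}+O(\ze^{n+1})\Big)dX^adX^b
\end{equation}
with $T$ as in~\eqref{stress}. This is the usual definition of the boundary stress tensor~\cite{dHSS}, in units where $16\pi G=1$. As $T$ is traceless, the Codazzi equation for the level sets of $\ze$ gives
\begin{equation}\label{Codazzi}
E(\pd_\ze,\pd_{X^a})=\tfrac12\ze^d\,\pd^bT_{ab}+O(\ze^n)\,.
\end{equation}
So~\eqref{evolq} is necessary.

Conversely, assume~\eqref{evolq}. Since $E$ vanishes on the level sets of~$t$, we have $E=dt\otimes\varpi+\varpi\otimes dt$ for a $1$-form~$\varpi$, whose components are $O(z^{n-2})$. The gradient of~$t$ is $\ell=-z^2e^{-2\be}\pd_z$, and $\Div\ell=d\,z\,e^{-2\be}\neq0$. The contracted Bianchi identity reads
\[
\cL_\ell\varpi+(\Div\ell)\,\varpi+(\Div\varpi)\,dt-d(\varpi(\ell))=0\,,
\]
where all operations are now those of space-time. Evaluating on~$\ell$ we get $\varpi(\ell)=0$. Evaluating on~$\pd_i$ we get $z\varpi_i'=d\cdot\varpi_i$, so $\varpi_i=c_i(t,x)z^d$. As $\pd_\ze=\pd_z-\pd_t+O(z^n)$, Equation~\eqref{Codazzi} forces $c_i=0$. Then $\varpi=f\,dt$ with $\ell f+f\Div\ell=0$. Thus $f=c_0(t,x)z^d$, and~\eqref{Codazzi} with $a=0$ gives $c_0=0$.
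\end{proof}

\section{Relaxation to a black brane}\label{S.branes}

The black brane with pressure $P$ and velocity $u=(u^0,\vec u\,)$ is the Einstein metric
\begin{equation}\label{brane}
g_q=\ze^{-2}\big[(\eta_{ab}+s\,u_au_b)\,dX^adX^b+2u_a\,dX^ad\ze\big]\,,\qquad s:=P\ze^n\,.
\end{equation}
Its horizon is at $s=1$. Let us set
\[
w:=|\vec u|^2\,,\qquad \xi:=ws\,,\qquad \ka:=\frac{d-1}{2d}\in\Big[\frac14,\frac12\Big)\,,\qquad U_q:=\frac{s\,u^0\vec u}{1+\xi}\,,
\]
and change coordinates by
\begin{equation}\label{change}
X=(t,x)+\int_0^\ze\frac{\sqrt{1+\xi}\,(1,U_q)-u}{1-s}\,d\ze\,,\qquad z=\ze\,(1+\xi)^{-1/(2d)}\,.
\end{equation}
The integrand is regular at $s=1$, and $\ze\mapsto z$ is an analytic diffeomorphism of $[0,\infty)$, with $Pz^n=s(1+\xi)^{\ka-1}$. In these coordinates $g_q$ is in Bondi form, with $U=U_q$ and
\begin{equation}\label{braneB}
h_q=\frac{I+s\,\vec u\otimes\vec u}{(1+\xi)^{1/d}}\,,\qquad e^{2\be_q}=\frac{(1+\xi)^\ka}{1+\ka\xi}\,,\qquad V_q=(1-s)\,\Psi(\xi)\,,
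\end{equation}
where $\Psi(\xi):=(1+\ka\xi)(1+\xi)^{\ka-2}$. Expanding at $z=0$ one finds $T=\Tid(q)$. Furthermore,
\begin{equation}\label{monotone}
V_q'(z)<0\qquad\text{for all }z>0\,.
\end{equation}
Indeed, $\pd_sV_q=w\Psi_\xi-(\Psi+\xi\Psi_\xi)$. Here $\Psi_\xi<0$, and
\[
\Psi+\xi\Psi_\xi=(1+\xi)^{\ka-3}\big(1+(3\ka-1)\xi+\ka^2\xi^2\big)>0
\]
because $3\ka-1\geq-\ka$.

From now on $\cK:=q_0(\TT^d)$, and $\Phi_s$ denotes the flow of the holomorphic vector field $\frac12V_q(z)\pd_z$. On the real axis it follows outgoing light rays to the past.

\begin{lemma}\label{L.domain}
There are an arbitrarily small convex neighborhood $\cD\subset\CC$ of $[0,Z]$, symmetric about the real axis, and a complex neighborhood $\cN$ of $\cK$ such that, for $q\in\cN$, $z\in\overline\cD$ and $s\geq0$, we have $\Phi_s(z)\in\overline\cD$ and
\begin{equation}\label{inward}
\dist(\Phi_s(z),\pd\cD)\geq c_1\min\{1,\dist(z,\pd\cD)+s\}\,,\qquad c_1>0\,.
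\end{equation}
Moreover, $V_q$ has exactly one zero in $\overline\cD$, which is simple and interior.
\end{lemma}

\begin{proof}
By~\eqref{monotone} and $V_q(0)=1$, there is a small $\theta>0$ such that
\begin{equation}\label{theta}
\theta V_q(a)-(1+\theta a)V_q'(a)>0
\end{equation}
for all $q\in\cK$ and $a\in[0,Z+1]$. This remains true on $[-a_0,Z+a_0]$ for small $a_0>0$. We take the trapezoid
\[
\cD:=\{a+ib:\ -a_0<a<Z+a_0,\ |b|<b_0(1+\theta a)\}\,.
\]
For small $b_0$ the vector field points strictly inward on the vertical sides, since $V_q(-a_0)>0>V_q(Z+a_0)$. On the other two sides, the derivative of $b_0(1+\theta a)-|b|$ along the flow is $b_0/2$ times the left hand side of~\eqref{theta}, up to $O(b_0^3)$, so it is positive too. These conditions persist for $q$ in a complex neighborhood of~$\cK$.

By compactness there is $c_1\in(0,1)$ such that the distance to the line containing any given side increases at rate at least $c_1$ while it is smaller than~$c_1$. This gives~\eqref{inward}. An inward pointing field has winding number one along $\pd\cD$, which proves the last claim.
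\end{proof}

We take $\cD$ and $\cN$ so small that $\TT^d\times\overline\cD\subset\cU$, that $\dist(\cdot,\pd\cD)\leq1$ on $\cD$, and that $H_q$, the functions~\eqref{braneB} and the corresponding $\cE^{-1}$ are holomorphic near $\overline\cN\times\overline\cD$.

Let $\cF_0$ be the operator obtained from $\cF$ by dropping all $x$-derivatives. By Proposition~\ref{P.reduced}, $\cF_0(q,H_q)=0$. We denote by $L_q$ the derivative of $\cF_0(q,\cdot)$ at~$H_q$. Let us say that an operator has \emph{order zero} if it is a finite sum of compositions of operators~$R_a$ and of multiplications by functions (with values in linear maps) that are holomorphic near $\overline\cN\times\overline\cD$.

\begin{lemma}\label{L.structure}
We have $L_q=\frac12V_q\pd_z+K_q$ with $K_q=z^{-1}B_q$, where $B_q$ has order zero and $B_qW$ vanishes at $z=0$ for all~$W$.
\end{lemma}

\begin{proof}
By~\eqref{evolH}, $\cF_0=\frac12VH'+z^{-1}(\frac n2VH+\cE^{-1}\hat\Pi)$, and the expression in parentheses vanishes at $z=0$ for every~$H$. So it suffices to see that the variations of $V$ and $\hat\Pi$ are of order zero in the variation $W$ of~$H$. For a multiplier~$M$,
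\[
R_a(MzW')=MW-R_a\big((aM+zM')W\big)
\]
has order zero. By~\eqref{int1} this settles the variation of $z^{-2n}\be$. Since $Q=p$ and $\Theta=\frac12z^{2d}e^{2\be}p\otimes p$, those of $\hat\phi$ and~$V$ follow. Finally, the inverse of $z\pd_z+\frac d2-z^n\cB$ is $MR_{d/2}M^{-1}$, where $M'=z^d\cB M$ and $M(0)=I$. Hence the same identity takes care of~$\hat\Pi$.
\end{proof}

The next result is the source of all the decay in this paper. The splitting into three channels is the familiar one~\cite{KI}, and the final integration by parts is a variant of an argument of Horowitz and Hubeny~\cite{HH}. What requires care is that the perturbations are homogeneous in a frame in which the brane moves, so in its rest frame they have complex wave vectors.

\begin{proposition}\label{P.modes}
Let $q\in\cK$ and $\Real\ga\geq0$. If $W$ is holomorphic in $\cD$ and $L_qW=\ga W$, then $W=0$. If $W$ is only smooth on $[0,z_h(q)]$ and $L_qW=0$, then $W=0$ on this interval.
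\end{proposition}

\begin{proof}
For $x$-independent solutions, \eqref{main3} and~\eqref{main4} read
\begin{gather}
(z^{-n}V)'=e^{2\be}\Big(-\frac n{z^{n+1}}+\frac{z^d}{2d}\,p^Th^{-1}p\Big)\,,\label{hom1}\\
\pd_t(z^{-d}h^{-1}h')+(z^{-d}h^{-1}\pd_th)'-(z^{-d}Vh^{-1}h')'=z^de^{2\be}\Big(h^{-1}pp^T-\frac{p^Th^{-1}p}dI\Big)\,.\label{hom2}
\end{gather}
The function $e^{\ga t}W$ gives a solution of the linearization of~\eqref{main1}, \eqref{hom1} and~\eqref{hom2} with $q$ fixed. We call $k,b,v$ the variations of $h,\be,V$, so that $k=O(z^n)$, $b=O(z^{2n})$ and $v=O(z^{n+1})$, and we drop the subscript $q$ from the background. After a rotation, $p$ is parallel to the first axis and
\begin{equation}\label{diag}
h=\diag(e^{(d-1)\chi},e^{-\chi},\dots,e^{-\chi})\,,\qquad e^{d\chi}=1+\xi\,.
\end{equation}
The linearized equations commute with the orthogonal group of the last $d-1$ coordinates, so they split into tensor, vector and scalar parts. We claim that each part reduces to an equation
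\begin{equation}\label{master}
\pd_t(af')+(a\,\pd_tf)'-(aVf')'=0\,,\qquad f=O(z^n)\,,
\end{equation}
where $z^da$ is analytic and positive on $[0,z_h]$.

In the tensor and vector parts $b=v=0$ by symmetry. In the tensor part $k=e^{-\chi}f$, with $f$ a traceless symmetric matrix in the last $d-1$ coordinates, and~\eqref{hom2} gives~\eqref{master} with $a=z^{-d}$. In the vector part $k_{1j}=e^{-\chi}f$ for some $j\geq2$. The $(1,j)$ entry of the variation of $h^{-1}\pd h$ is then $e^{-d\chi}\pd f$, and that of the right hand side of~\eqref{hom2} is zero. We obtain~\eqref{master} with $a=z^{-d}/(1+\xi)$.

In the scalar part $h$ keeps the diagonal form in~\eqref{diag}. With $\cP:=z^d|p|^2e^{-(d-1)\chi}/d$, the nonlinear equations are
\begin{gather*}
\be'=-\tfrac{d-1}8z\chi'^2\,,\qquad (z^{-n}V)'=e^{2\be}\big(-nz^{-n-1}+\tfrac12\cP\big)\,,\\
\pd_t(z^{-d}\chi')+(z^{-d}\pd_t\chi)'-(z^{-d}V\chi')'=e^{2\be}\cP\,.
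\end{gather*}
On the background put $J:=z^{-d}V\chi'$ and $\vartheta:=\frac{d-1}2z\chi'$, so that $J'=-e^{2\be}\cP$. If $\psi$ is the variation of~$\chi$, the first two equations give
\[
2b'=-\vartheta\psi'\,,\qquad \big(z^{-n}(v-2bV)\big)'=\tfrac{d-1}2(J\psi)'\,.
\]
By the behavior at $z=0$, it follows that $v=(2b+\vartheta\psi)V$. When this is inserted in the third equation, $b$ cancels and we are left with
\begin{equation}\label{scalar}
\pd_t(z^{-d}\psi')+(z^{-d}\pd_t\psi)'-(z^{-d}V\psi')'=\big((\vartheta+d-1)J\big)'\psi\,.
\end{equation}
This equation has the stationary solution
\[
\psi_0:=\frac{1+2\ka w-\ka\xi}{1+\ka\xi}\,.
\]
For $w=0$ this is trivial. For $w>0$ one has $z\chi'=\frac nd\frac\xi{1+\ka\xi}$ and $J=\frac{nP}d\frac{w-\xi}{1+\xi}$, whence
\[
(\vartheta+d-1)J=nP(\psi_0-1)\,,\qquad z^{-d}V\psi_0'=nP(w-\xi)\,\pd_\xi\psi_0=\tfrac12nP(1-\psi_0^2)\,,
\]
and~\eqref{scalar} follows. On $[0,z_h]$ we have $\xi\leq w$, so $\psi_0\geq1$. Therefore $f:=\psi/\psi_0$ satisfies~\eqref{master} with $a=z^{-d}\psi_0^2$, and the claim is proved.

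For our mode, \eqref{master} is $\ga(2af'+a'f)=(aVf')'$. If $\ga=0$, then $aVf'$ is constant and vanishes at~$z_h$, so $f=0$. This only uses that $f$ is smooth on $[0,z_h]$. If $\ga\neq0$, we multiply by $\overline{\ga f}$, take real parts and integrate to get
\[
|\ga|^2\,a(z_h)\,|f(z_h)|^2+\Real\ga\int_0^{z_h}aV|f'|^2\,dz=0\,.
\]
Hence $f(z_h)=0$. If $f$ vanished there to a finite order $j\geq1$, the leading term of the equation would give $2\ga=jV'(z_h)<0$, which is false. So $f=0$ by analyticity.
\end{proof}

Let $\cO(\overline\cD)$ be the space of functions that are continuous on $\overline\cD$ and holomorphic in~$\cD$, with the supremum norm. We shall also use the Banach algebras $\cY^0$ and $\cY^1$ of holomorphic functions on $\cD$ defined by the norms
\[
\|f\|_{\cY^0}:=\sup_\cD\big(|f|+\dist(z,\pd\cD)^{1/2}|f'|\big)\,,\qquad \|f\|_{\cY^1}:=\|f\|_{\cY^0}+\|f'\|_{\cY^0}\,.
\]
By the Hardy--Littlewood lemma, they consist of the holomorphic functions of class $C^{1/2}(\overline\cD)$ and $C^{1,1/2}(\overline\cD)$, respectively. On each of the three spaces $R_a$ is bounded, and so is division by~$z$ of functions vanishing at the interior point~$0$. Therefore $K_q$ is bounded on them too. As in Warnick's approach to quasinormal modes~\cite{Warnick}, we regard $L_q$ as the generator of a semigroup.

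\begin{corollary}\label{C.decay}
After shrinking $\cN$, there are $C,c>0$ such that for all $q\in\cN$ the operator $L_q$ generates a strongly continuous semigroup on $\cO(\overline\cD)$ with
\[
\|e^{tL_q}\|\leq Ce^{-2ct}\,.
\]
Moreover, $L_q:\cY^1\to\cY^0$ is invertible.
\end{corollary}

\begin{proof}
The maps $W\mapsto W\circ\Phi_t$ form a strongly continuous contraction semigroup. They are compact for $t>0$, by~\eqref{inward} and Montel's theorem. Since $K_q$ is bounded, $e^{tL_q}$ is also compact for $t>0$, and its nonzero spectrum consists of numbers $e^{t\ga}$ with $\ga$ an eigenvalue of~$L_q$ \cite[Proposition~3.1.4 and Theorem~2.2.4]{Pazy}. For $q\in\cK$, Proposition~\ref{P.modes} then yields a time $t_q$ with $\|e^{t_qL_q}\|<\frac12$.

For each $t>0$, composition with $\Phi_t$ is norm continuous in~$q$ by~\eqref{inward} and Cauchy's estimate. So is $K_q$, and by dominated convergence in the Duhamel series so is $e^{tL_q}$. Hence $\|e^{t_qL_{q'}}\|<\frac12$ for complex $q'$ near~$q$, and a finite cover of $\cK$ gives the decay estimate.

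The map $\pd_z:\cY^1\to\cY^0$ is onto and its kernel consists of the constants. Multiplication by $V_q$ is injective on $\cY^0$, and its range consists of the functions that vanish at the zero of~$V_q$. Thus $V_q\pd_z$ is Fredholm of index zero. As $K_q:\cY^1\to\cY^0$ is compact, the same is true of $L_q$, which is injective by the decay estimate.
\end{proof}

\section{Peeling off the gradient expansion}\label{S.peeling}

Following the $x$-derivatives through~\eqref{integral}, we see that $\be$ contains none, that each term of $Q$ and $U$ contains at most one, and that each term of $\Theta$, $V$ and $\hat\Pi$ contains at most two. In the macroscopic variables the reduced equations are therefore
\begin{equation}\label{macro}
\pd_\tau q+\Div_y\bj(q,H)=0\,,\qquad \ep\,\pd_\tau H=\cF_0(q,H)+\ep\cF_1[q,H]+\ep^2\cF_2[q,H]\,.
\end{equation}
At each point $(\tau,y)$, $\cF_j$ is a polynomial in the $y$-derivatives of $(q,H)\in\CC^n\times\cY^1$, with $j$ derivatives in each term and with values in~$\cY^0$. Its coefficients are holomorphic in $(q,H)$ as long as $\cE$ is invertible. This follows from~\eqref{cancel} and the properties of $\cY^0$ and $\cY^1$ listed above.

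By an \emph{expression of weight~$k$} we mean a polynomial in the $y$-derivatives of~$q$, with $k$ derivatives in each term, whose coefficients are holomorphic maps $\cN\to\cY^1$ evaluated at~$q$. If $G[q]$ is such an expression, $DG[q]$ denotes its linearization, which is a differential operator in~$y$.

\begin{theorem}\label{T.peeling}
There is a unique formal series $H^\infty[q]=\sum_{k\geq0}\ep^kH_k[q]$, with $H_k$ of weight~$k$ and $H_0[q]=H_q$, such that
\begin{equation}\label{invariance}
-\ep\,DH^\infty[q]\,\Div_y\bj(q,H^\infty[q])=\sum_{j=0}^2\ep^j\cF_j\big[q,H^\infty[q]\big]\,.
\end{equation}
At a point where $p=0$ we have
\begin{equation}\label{H1}
nH_1[q]\big|_{z=0}=-2P^{d/n}\,\Sigma\,,
\end{equation}
where $\Sigma$ is the symmetric traceless part of $\pd_{y^i}u_j$.
\end{theorem}

\begin{proof}
At order zero~\eqref{invariance} holds because $\cF_0(q,H_q)=0$. At order $k\geq1$ it says that $L_qH_k$ equals a $\cY^0$-valued expression of weight~$k$ which is built from $H_0,\dots,H_{k-1}$. By Corollary~\ref{C.decay}, this determines~$H_k$.

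By~\eqref{braneB}, $h_q-I$ and $\be_q$ are $O(|p|^2)$ and $U_q=z^np/n+O(|p|^3)$. So at a point where $p=0$ the first derivatives of $h_q$ and $\be_q$ vanish, and $\pd_{y^i}p_j=nP\,\pd_{y^i}u_j$. With $k:=z^nH_1$, we get to first order in~$\ep$
\[
h=I+\ep k\,,\qquad \Pi=\ep\big(2Pz^n\Sigma-\tfrac12Vk'\big)\,,\qquad \Theta^\circ=\ep\,nPz^d\,\Sigma\,,
\]
where $V=1-Pz^n$. Equation~\eqref{main4} becomes $(z^{-d}Vk')'=2P\Sigma$. Integrating from $0$ to $z_h=P^{-1/n}$, where $V$ vanishes, we obtain~\eqref{H1}.
\end{proof}

Since $\cK$ could be any compact subset of $\cQ$, and $H_k$ is unique by Proposition~\ref{P.modes}, these expressions are defined on all of $\cQ$ and depend only on~$n$. Inserting $H^\infty[q]$ in~\eqref{stress} we obtain a formal constitutive relation
\begin{equation}\label{constitutive}
T^\infty[q]=\Tid(q)+\sum_{k\geq1}\ep^kT_k[q]\,.
\end{equation}

The expansions of~\cite{BHMR,VR,HY,BLMMS} are written in other coordinates. For a flat boundary they are built in the following class, in which no gauge condition is imposed. By Borel's lemma, it makes no difference whether we use formal series in $\ep$ or smooth functions of~$\ep$.

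\begin{definition}\label{D.formal}
A \emph{formal long-wave solution} is a family of metrics $g=\ze^{-2}\bar g$ in coordinates $(X,\ze)$ with the following properties. The components of $\bar g$ are smooth functions of $(Y,\ze,\ep)$, where $Y:=\ep X$ ranges over an open set and $\ze$ ranges from $0$ to a value beyond the horizon. At $\ep=0$ they are those of~\eqref{brane}, with parameters $P(Y)$ and $u(Y)$. The boundary metric is~$\eta$, and $\ze^2(\Ric(g)+ng)=O(\ep^\infty)$.
\end{definition}

\begin{proposition}\label{P.formal}
Locally in $Y$ and modulo $O(\ep^\infty)$, every formal long-wave solution can be put in Bondi form, and then $H=H^\infty[q]$ between the boundary and the horizon. In particular, its stress tensor is $T^\infty[q]$. Conversely, every formal series $q$ with leading term in $\cQ$ and $\pd_aT^\infty[q]^{ab}=0$ comes from a formal long-wave solution.
\end{proposition}

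\begin{proof}
Extend the boundary coordinates $(t,x)$ so that they are constant along the future null geodesics of $\bar g$ that leave the boundary orthogonally to its slices of constant~$t$. Define $z$ by $\det(g_{ij})=z^{-2d}$. The geodesic equations depend smoothly on the parameters $(\ep t,\ep x,\ep)$, so $X-(t,x)$ and $\ze$ are smooth functions of $(\ep t,\ep x,z,\ep)$. At $\ep=0$ they are given by~\eqref{change}. Hence for small $\ep$ this is a change of coordinates up to and slightly beyond the horizon. The metric takes the form~\eqref{Bondi}, with coefficients that are smooth in $(\tau,y,z,\ep)$ and are those of a brane at $\ep=0$.

As the boundary is flat, the Fefferman--Graham recursion~\cite{FG} shows that in their coordinates the rescaled metric is $d\ze^2+\eta+O(\ze^n)$, modulo $O(\ep^\infty)$. In those coordinates the geodesics are $X=(t+\ze,x)+O(\ze^{n+1})$, and $z=\ze+O(\ze^{n+1})$. This gives the decay at $z=0$ required in the Bondi form. The proof of Proposition~\ref{P.reduced} applies order by order, so $(q,H)$ solves~\eqref{macro} formally.

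Let $q^{(0)}$ be the leading term of~$q$. Suppose that $H-H^\infty[q]=\ep^NW+O(\ep^{N+1})$ in the region $z\leq z_h(q^{(0)})$, as is the case for $N=1$. The value of $\cF_j$ at $z$ only involves the segment $[0,z]$. Subtracting~\eqref{invariance} from~\eqref{macro} we therefore get $L_{q^{(0)}}W=0$ in this region, and $W=0$ by Proposition~\ref{P.modes}. The first assertion follows by induction.

For the converse, $(q,H^\infty[q])$ solves~\eqref{macro} formally, so it defines a formal Einstein metric in Bondi form. The change of coordinates~\eqref{change} with parameters $q^{(0)}(\ep t,\ep x)$ brings it to the form of Definition~\ref{D.formal}.
\end{proof}

Let us write $\pi(T):=T-\tilde P(\eta+n\,\tilde u\otimes\tilde u)$ for the viscous part of~$T$. It is a smooth function of $T$ near the ideal tensors, and it vanishes on them.

\begin{corollary}\label{C.viscosity}
If the time derivatives of $u$ are computed from the Euler equations,
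\[
\pi\big(\Tid(q)+\ep T_1[q]\big)=-2\ep P^{d/n}\,\Sigma(u)+O(\ep^2)\,.
\]
\end{corollary}

\begin{proof}
This is a statement about the values of $q$ and $\pd_yq$ at one point. Any such values are attained by the leading term of a local formal solution of $\pd_aT^\infty[q]^{ab}=0$: one solves the Euler equations, which are symmetrizable hyperbolic~\cite{LU}, and then a sequence of linearized Euler equations. So it suffices to prove the identity for the stress tensor of a formal long-wave solution. Definition~\ref{D.formal} is invariant under Lorentz transformations of~$X$, and $T$ transforms as a tensor by~\eqref{FG}. We may thus assume that the leading term of $p$ vanishes at the point. There $H_q=O(\ep^2)$ and $\tilde u^i=O(\ep)$. By Proposition~\ref{P.formal}, modulo $O(\ep^2)$ we have $\pi^{0a}=0$ and $\pi^{ij}=\ep n(H_1)_{ij}|_{z=0}$, and~\eqref{H1} concludes the proof.
\end{proof}

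\section{Adapted spaces of holomorphic functions}\label{S.spaces}

Fix $\si\in(0,1]$ so small that $q_0$ extends holomorphically to a neighborhood of the strip $|\Imag y|\leq\si$, maps this strip into~$\cN$, and the product of the strip with $\overline\cD$ lies in~$\cU$. We factor
\[
\ep=\la\de\,,\qquad\text{so that}\qquad \pd_{x^i}=\la\,\de\pd_{y^i}\,.
\]
Eventually $\la$ will be a small fixed number, but for now we treat $\la$ and $\de\in(0,1]$ as independent parameters. Given $\La\geq2$, we define
\begin{gather*}
\rho:=\si-|\Imag y|-\de(\La t+|z|)\,,\qquad r:=\min\{\dist(z,\pd\cD),\ \rho/\de\}\,,\\
\Om:=\{(t,y,z)\in[0,\infty)\times(\CC^d/\ZZ^d)\times\cD:\ \rho>0\}\,,\qquad \bD:=(\pd_z,\de\pd_y)\,.
\end{gather*}
All functions on $\Om$ will be continuous, and holomorphic in $(y,z)$. \emph{From now on no constant depends on~$\de$. Until $\La$ is fixed in Section~\ref{S.linear}, no constant depends on $\La$ either.}

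For a weight $\om=\rho^{-\al}$ with $0\leq\al\leq1$ we set
\[
|f|_{0,\om}:=\sup_\Om\,\om^{-1}\big(|f|+r^{1/2}|\bD f|\big)\,,\qquad |f|_{1,\om}:=|f|_{0,\om}+|\bD f|_{0,\om}\,.
\]
Weights of this kind are classical in proofs of the Cauchy--Kovalevskaya theorem~\cite{Walter}. For $k=0,1$, the space $\cA^k$ is defined by the norm
\[
\|f\|_k:=|f|_{k,1}+|\pd_yf|_{k,\rho^{-1/2}}\,.
\]
By the Leibniz rule, $\cA^0$ and $\cA^1$ are Banach algebras (up to a constant factor in the norm). By the chain rule, composition with a function that is holomorphic near the closure of the range of $f$ is a bounded holomorphic map on a neighborhood of $f$ in $\cA^k$.

Around a point of $\Om$, consider the ball of radius $r/4$ in the variables $(y/\de,z)$ and the ball of radius $\rho/2$ in the variable~$y$. On both of them $\rho$ and $r$ change at most by a factor of~$2$. Hence Cauchy's estimate gives
\begin{gather}
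|\bD f|\leq C\om r^{-1}\sup_\Om\om^{-1}|f|\,,\qquad |\bD^2f|\leq C\om r^{-3/2}|f|_{0,\om}\,,\label{Cauchy1}\\
|\pd_yf|_{k,\rho^{-1}}\leq C|f|_{k,1}\,,\qquad |\pd_y^2f|+r^{1/2}|\bD\pd_y^2f|\leq C\rho^{-3/2}\|f\|_0\,.\label{Cauchy2}
\end{gather}

The next lemma explains the term $\de|z|$ in the definition of~$\rho$: an integration in~$z$ gains a derivative in every direction.

\begin{lemma}\label{L.Ra}
For $a\geq1$ and $k=0,1$,
\[
|R_af|_{k,\om}\leq\frac Ca|f|_{k,\om}\,,\qquad \big|f|_{z=0}\big|_{k,\om}\leq C|f|_{k,\om}\,,\qquad |zR_af|_{1,\om}\leq C_a|f|_{0,\om}\,.
\]
The same bounds hold for the norms $\|\cdot\|_k$.
\end{lemma}

\begin{proof}
Fix $(t,y)$ and let $0\leq s\leq1$. We have $\rho(sz)=\rho(z)+\de(1-s)|z|$, and $\dist(\cdot,\pd\cD)$ is concave on $\cD$ and positive at~$0$. Therefore
\begin{equation}\label{radial}
\om(sz)\leq\om(z)\,,\qquad r(sz)\geq C^{-1}\big(r(z)+(1-s)|z|\big)\,.
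\end{equation}
The first two bounds follow at once. For the third one, notice that $\pd_z(zR_af)=f+(1-a)R_af$ is controlled in the norm $|\cdot|_{0,\om}$. It remains to estimate the pure $y$-derivatives. By~\eqref{Cauchy1} and~\eqref{radial}, for $j=1,2$ we have
\[
|(\de\pd_y)^jzR_af|\leq C\om|f|_{0,\om}\int_0^1\frac{|z|\,ds}{(r+(1-s)|z|)^{j-1/2}}\,.
\]
The integral is at most $C$ if $j=1$ and at most $Cr^{-1/2}$ if $j=2$. The last assertion holds because the three operators commute with~$\pd_y$.
\end{proof}

To integrate the conservation law we will use the following estimate.

\begin{lemma}\label{L.time}
The operators $\cI_jf:=\int_0^t\de\pd_{y^j}f\,dt'$ are bounded on $\cA^0$ and on $\cA^1$.
\end{lemma}

\begin{proof}
When $t'$ decreases, $r$ does not decrease and $\rho$ increases at the rate $\de\La$. Hence
\[
\de\int_0^t\rho^{-1/2}\,dt'\leq1\,,\qquad \de\int_0^t\rho^{-3/2}\,dt'\leq\rho(t)^{-1/2}\,.
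\]
The first inequality bounds $|\cI_jf|_{0,1}$ by $\|f\|_0$. The second one and~\eqref{Cauchy2} bound $|\pd_y\cI_jf|_{0,\rho^{-1/2}}$. Finally, $\cI_j$ commutes with~$\bD$.
\end{proof}

\section{Nonlinear estimates in the adapted spaces}\label{S.nonlinear}

We write $\cF(q,H;\la)$ for the operator~\eqref{evolH} with $\pd_i:=\la\de\pd_{y^i}$. The unknown $q$ is always an element of $\cA^1$ that does not depend on~$z$. The time-independent functions $q_0$ and $H_{q_0}$ are bounded in~$\cA^1$.

\begin{theorem}\label{T.nonlinear}
There is $\nu_0>0$ such that $\cF$ is a holomorphic map from the set
\[
\|q-q_0\|_1+\|H-H_{q_0}\|_1<\nu_0\,,\qquad |\la|<1\,,
\]
into $\cA^0$, and $\|\cF(q,H;\la)\|_0\leq C$ on this set.
\end{theorem}

\begin{proof}
Division by $z$ is not bounded on the functions of $\cA^0$ that vanish at $z=0$, so we use an intermediate space. Let $\cC$ consist of the functions $f=f_0+zf_1$, with $f_0\in\cA^1$ independent of~$z$ and $f_1\in\cA^0$. It is a Banach algebra with the norm $\|f_0\|_1+\|f_1\|_0$, and its elements that vanish at $z=0$ form the space $z\cA^0$. The identities
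\[
f=f|_{z=0}+zR_1f'\,,\qquad R_a(f_0+zf_1)=a^{-1}f_0+zR_{a+1}f_1
\]
and Lemma~\ref{L.Ra} show that $\cA^1\subset\cC$, that $R_a$ maps $\cC$ into $\cA^1$, and that its norm on $\cC$ is at most $C/a$.

Let $\cC'$ be the set of sums $f+\pd_if^i$ with $f,f^i\in\cC$. Since $R_a$ commutes with~$\pd_i$,
\begin{equation}\label{gain}
zR_a\,\cC'\subset z\cA^0\subset\cC\,.
\end{equation}
By the Leibniz rule, $\cC'$ is preserved under multiplication by any $F$ with $F,\pd_iF\in\cC$.

We now go through~\eqref{integral}. Each inclusion below is given by a formula that is holomorphic and bounded in $(q,H,\la)$; for $\cC'$ this refers to the functions $f,f^i$. For small $\nu_0$, the entries of $\cE$ and $\cE^{-1}$ are in $\cA^1$. We have $h^{\pm1}\in I+z^n\cA^1$ and $h_1\in\cC$. By~\eqref{int1}, $\be\in z^{2n}\cA^1$ and $\be'\in z^{2n-1}\cC$. In particular, $\pd_ih^{\pm1}$, $\pd_ie^{\pm2\be}$ and the Christoffel symbols of $h$ belong to $z^n\cA^0\subset z^d\cC$, and $\pd_i\be\in z^{2n-1}\cC$. Thus multiplication by $h^{\pm1}$ and $e^{\pm2\be}$ preserves~$\cC'$.

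The expression in parentheses in~\eqref{int2} is therefore in~$\cC'$, and $Q\in\cC$ by~\eqref{gain}. By~\eqref{int3}, $U\in z^n\cA^1$ and $U'\in z^d\cC$. It follows that
\[
z^{-n}(\cL_Uh)^\circ\in\cA^0\,,\qquad \Theta\in z^d\cC'\,.
\]
Then~\eqref{int4} and~\eqref{gain} give $\hat\phi,V\in\cC$. In~\eqref{int5} we have $R_{d/2}z^{1-d}\Theta^\circ=zR_{d/2+1}z^{-d}\Theta^\circ\in\cC$. Moreover, with $a=d/2$,
\[
(R_az^n\cB)^k=z^{nk}\,R_{a+nk}\cB\cdots R_{a+2n}\cB\,R_{a+n}\cB
\]
has norm at most $C^k/k!$ on $\cC$. So the Neumann series for~\eqref{int5} converges and $\hat\Pi\in\cC$. By~\eqref{cancel}, $\hat\Pi+\frac12Vh_1\in z\cA^0$, and the theorem follows from~\eqref{evolH}.
\end{proof}

\section{Estimates for the linearized evolution}\label{S.linear}

For $\la=0$ the equations decouple in~$y$, and $(q_0,H_{q_0})$ is a stationary solution. In this section we study the linearization $L:=L_{q_0(y)}$, that is, the problem
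\begin{equation}\label{linear}
\pd_tW=LW+F\quad\text{in }\Om\,,\qquad W|_{t=0}=0\,.
\end{equation}
We omit the subscript $q_0(y)$ from $V$, $K$ and $B$.

\begin{theorem}\label{T.linear}
Suppose that $\La$ is large enough. If $|F|_{0,\om}<\infty$, then~\eqref{linear} has a unique solution $W=:\cG F$ with $|W|_{1,\om}<\infty$, and
\[
|\cG F|_{1,\om}\leq C|F|_{0,\om}\,,\qquad \|\cG F\|_1\leq C\|F\|_0\,.
\]
\end{theorem}

\begin{proof}
The proof has four steps.\smallskip

\noindent{\em The damped transport equation.} The solution of $\pd_tW-\frac12VW'+\mu W=F$ with zero initial datum is
\[
\cT_\mu F(t,y,z):=\int_0^te^{-\mu s}F(\Gamma_s)\,ds\,,\qquad \Gamma_s:=(t-s,y,\Phi_s(z))\,.
\]
If $\La\geq\sup|V|$, Lemma~\ref{L.domain} shows that $\Gamma_s\in\Om$ and
\begin{equation}\label{charac}
\rho(\Gamma_s)\geq\rho+\tfrac12\de\La s\,,\qquad r(\Gamma_s)\geq c_1\min\{1,r+s\}\,,\qquad \om(\Gamma_s)\leq\om\,.
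\end{equation}
The first and second derivatives of $\Phi_s(z)$ with respect to $(y,z)$ are at most $Ce^{Cs}$. Hence, for all large $\mu$ and $k\leq2$,
\begin{equation}\label{chain}
|\bD^k\cT_\mu F|\leq C\int_0^te^{-\mu s/2}\sum_{j\leq k}|\bD^jF|(\Gamma_s)\,ds\,,
\end{equation}
with $C$ independent of~$\mu$. By~\eqref{charac}, the integrals of $e^{-\mu s/2}r(\Gamma_s)^{-1/2}$ and $e^{-\mu s/2}r(\Gamma_s)^{-3/2}$ are bounded by $C$ and $Cr^{-1/2}$, respectively. Together with~\eqref{Cauchy1}, this gives
\begin{equation}\label{transport}
|\cT_\mu F|_{1,\om}\leq C|F|_{0,\om}\,.
\end{equation}

\noindent{\em The singular term.} Let $|W|_{1,\om}\leq1$. By Lemmas~\ref{L.structure} and~\ref{L.Ra}, $|BW|_{1,\om}\leq C$, and $KW=R_1\pd_zBW$ satisfies $|KW|_{0,\om}\leq C$. Put $z_0:=\frac12\dist(0,\pd\cD)$. Where $|z|\geq z_0$, the function $KW=BW/z$ obeys the same pointwise bounds as $BW$. Where $|z|\leq z_0$ we have $r\geq\min\{z_0,\rho/\de\}$, and we use~\eqref{Cauchy1}. In both regions
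\[
|KW|\leq C\om\,,\quad |\bD KW|\leq C\om\big(1+(\de/\rho)^{1/2}\big)\,,\quad |\bD^2KW|\leq C\om\big(r^{-1/2}+(\de/\rho)^{3/2}\big)\,.
\]
We insert these bounds in~\eqref{chain}. By~\eqref{charac},
\begin{gather*}
\int_0^te^{-\mu s/2}\Big(\frac\de{\rho(\Gamma_s)}\Big)^{1/2}ds\leq\frac C{(\mu\La)^{1/2}}\,,\qquad \int_0^t\Big(\frac\de{\rho(\Gamma_s)}\Big)^{3/2}ds\leq\frac C{\La r^{1/2}}\,,\\
\int_0^te^{-\mu s/2}\,r(\Gamma_s)^{-1/2}\,ds\leq\frac C{\mu r^{1/2}}\,.
\end{gather*}
Therefore $|\cT_\mu KW|_{1,\om}\leq C(\mu^{-1}+\La^{-1})$. We fix $\mu$ so that this is at most $\frac12$ for all large~$\La$. By~\eqref{transport} and a Neumann series, the problem~\eqref{linear} with $L-\mu$ in place of $L$ has a unique solution, and it satisfies $|W|_{1,\om}\leq C|F|_{0,\om}$.\smallskip

\noindent{\em Removing the damping.} The variable $t$ is bounded on $\Om$, so conjugation by $e^{\mu t}$ shows that~\eqref{linear} has a unique solution of finite norm. We must bound it uniformly in~$\de$. Writing the equation as $\pd_tW=(L-\mu)W+F+\mu W$, we get $|W|_{1,\om}\leq C(|F|_{0,\om}+|W|_{0,\om})$. Let $S:=\sup\om^{-1}|W|$. By~\eqref{Cauchy1}, $r|\bD W|^2\leq C\om^2S\,|W|_{1,\om}$, so Young's inequality yields
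\begin{equation}\label{WS}
|W|_{1,\om}\leq C\big(|F|_{0,\om}+S\big)\,.
\end{equation}

To estimate $S$, let $Z_1:=1+\max_{\overline\cD}|z|$, fix $y$, and define $t_*$ by $\si-|\Imag y|-\de\La t_*=2\de Z_1$. For $0\leq t\leq t_*$ the section of $\Om$ is all of $\cD$. On it $r=\dist(z,\pd\cD)$, and $\rho$ varies at most by a factor of~$2$. So $W$ and $F$ are uniformly H\"older continuous in $z$, hence continuous in $t$ with values in $\cO(\overline\cD)$, and Duhamel's formula gives $W(t)=\int_0^te^{(t-s)L}F(s)\,ds$. By Corollary~\ref{C.decay},
\[
|W|\leq C\om|F|_{0,\om}\qquad\text{for }t\leq t_*\,.
\]
The remaining points of $\Om$ have $t_*<t\leq t_*+2Z_1/\La$. For them we integrate the bound $|\pd_tW|\leq C\om(|W|_{1,\om}+|F|_{0,\om})$ from $\max\{t_*,0\}$ to $t$, keeping $(y,z)$ fixed. Altogether,
\[
S\leq C|F|_{0,\om}+C\La^{-1}|W|_{1,\om}\,.
\]
For large $\La$, this and~\eqref{WS} prove the first estimate of the theorem.\smallskip

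\noindent{\em The slow derivative.} Let $F\in\cA^0$ and $W=\cG F$. By~\eqref{Cauchy2}, $|\pd_yW|_{1,\rho^{-1}}$ is finite. By uniqueness for the weight $\rho^{-1}$, it follows that $\pd_yW=\cG(\pd_yF+(\pd_yL)W)$. The operator $\pd_yL$ has the same structure as $L$, so
\[
|(\pd_yL)W|_{0,\rho^{-1/2}}\leq|(\pd_yL)W|_{0,1}\leq C|W|_{1,1}\leq C\|F\|_0\,.
\]
The first estimate with $\om=\rho^{-1/2}$ now gives the second one.
\end{proof}

We fix $\La$ from now on. We shall also need the estimate at a single value of~$y$, with a weight that depends on time.

\begin{corollary}\label{C.fixed}
Let $q\in\cN$, $t_1>0$ and $\om(t):=A+e^{-ct}$ with $A\geq0$. If $W$ is bounded in $\cY^1$ and solves $\pd_tW=L_qW+F$ on $[0,t_1]\times\cD$, then
\[
\sup_t\frac{\|W(t)\|_{\cY^1}}{\om(t)}\leq C\Big(\|W(0)\|_{\cY^1}+\sup_t\frac{\|F(t)\|_{\cY^0}}{\om(t)}\Big)\,,
\]
with $C$ independent of $q$, $t_1$ and $A$.
\end{corollary}

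\begin{proof}
Subtracting $e^{-ct}W(0)$, we may assume that $W(0)=0$. We repeat the first three steps of the previous proof with $r=\dist(z,\pd\cD)$, $\de/\rho=0$ and $t_*=t_1$. The monotonicity of the weight is replaced by $\om(t-s)\leq e^{cs}\om(t)$. The factor $e^{cs}$ is absorbed by $e^{-\mu s}$ in the first two steps, and by the decay $e^{-2cs}$ of the semigroup in the third.
\end{proof}

\section{Convergence of the iteration}\label{S.convergence}

We can now solve the reduced equations as a perturbation of the case $\la=0$.

\begin{theorem}\label{T.existence}
Let $\la,\nu>0$ be small enough and let $W_0$ be as in Theorem~\ref{T.main}. For every $\de\in(0,1]$, Equations~\eqref{evolH} and~\eqref{evolq} with $\pd_i=\la\de\pd_{y^i}$ have a solution on $\Om$ with initial data $(q_0,H_{q_0}+W_0)$ and
\begin{equation}\label{bound}
\|q-q_0\|_1+\|H-H_{q_0}\|_1\leq C(\la+\nu)\,.
\end{equation}
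It is real at real points, and it is the only solution with these data in a ball of fixed radius around $(q_0,H_{q_0})$ in~$\cA^1$.
\end{theorem}

\begin{proof}
We regard $W_0$ as a time-independent function on~$\Om$. By Cauchy's estimate, $\|W_0\|_1\leq C\nu$. The conservation law with its initial condition is the linear equation
\[
q=q_0-\la\sum_j\cI_j\,\bj^j(q,H)\,.
\]
By Lemmas~\ref{L.Ra} and~\ref{L.time}, for small complex $\la$ it has a unique solution $q=q(H,\la)\in\cA^1$. This solution is holomorphic in $(H,\la)$, and $\|q-q_0\|_1\leq C|\la|$ for bounded~$H$.

Write $H=H_{q_0}+W_0+W$. The remaining equation is
\begin{equation}\label{fixedpoint}
W=\cG\big(\cF(q(H,\la),H;\la)-LW\big)\,.
\end{equation}
By Theorems~\ref{T.nonlinear} and~\ref{T.linear}, its right hand side is a holomorphic function of $(W,W_0,\la)$ on a ball in $\cA^1\times\cA^1\times\CC$, with values in~$\cA^1$. The radius of the ball and the bound for the function are independent of~$\de$. At the origin the function and its derivative with respect to $W$ vanish, because $\cF(q_0,\cdot\,;0)=\cF_0(q_0,\cdot)$. By Cauchy's estimates, on a smaller ball its norm is at most $C(\la+\nu+\|W\|_1^2)$, and that of its derivative in~$W$ is at most $C(\la+\nu+\|W\|_1)$. For small $\la$ and $\nu$ it is therefore a contraction on a ball of fixed small radius. The iteration that starts at $W=0$ converges to the only fixed point in this ball, which satisfies~\eqref{bound}. All the iterates are real at real points.
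\end{proof}

Given $\la$, we now set
\[
\de:=\frac\ep\la\,,\qquad \ep_0:=\frac{\la\si}{4Z_1}\,,\qquad \tau_0:=\frac{\la\si}{4\La}\,.
\]
If $\ep\leq\ep_0$, $0\leq t\leq\tau_0/\ep$ and $|\Imag y|\leq\si/4$, then $\rho\geq\si/4\geq\de$ for all $z\in\cD$. Hence~\eqref{bound} implies that, at all these points $(t,y)$,
\begin{equation}\label{boundY}
|q-q_0|+\|H-H_{q_0}\|_{\cY^1}\leq C(\la+\nu)\,.
\end{equation}
The right hand sides of the reduced equations are holomorphic maps from bounded holomorphic functions on a product of a strip and a convex neighborhood of $[0,Z]$ to those on any relatively compact subdomain. Differentiating the equations repeatedly, we see that the solution is smooth in~$t$. By Proposition~\ref{P.reduced}, its restriction to real $y=\ep x$ and $z\in[0,Z]$ defines an Einstein metric $g$ in Bondi form, with the domain and the data stated in Theorem~\ref{T.main}.

\section{The gradient expansion revisited}\label{S.limit}

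It remains to estimate what is left when the terms of Theorem~\ref{T.peeling} are peeled off the solution. With $(q,H)$ the solution just constructed, let
\[
H^N:=\sum_{k=0}^N\ep^kH_k[q]\,,\qquad \De_N:=H-H^N\,.
\]
We take $\la$ and $\nu$ so small that, by~\eqref{boundY}, $q$ stays in a compact subset of~$\cN$, and in a compact subset of $\cQ$ for real~$y$.

\begin{theorem}\label{T.remainder}
If $\la$ and $\nu$ are small enough, then for all $N\geq0$, $\ep\leq\ep_0$, $t\leq\tau_0/\ep$ and $|\Imag y|\leq\si/8$,
\[
\|\De_N\|_{\cY^1}+\|\pd_t\De_N\|_{\cY^0}\leq C_N(\ep^{N+1}+e^{-ct})\,.
\]
\end{theorem}

\begin{proof}
Choose $\si/4=\si_{-1}>\si_0>\si_1>\cdots>\si/8$. We prove the bound for $|\Imag y|\leq\si_N$ by induction. On this strip all $y$-derivatives of $q$ and $H$ are bounded, by~\eqref{boundY} and Cauchy's estimate. In particular, the claim is trivial when $\ep$ is bounded below, and we may assume that $\ep$ is small depending on~$N$.

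We have $\De_N=\De_{N-1}-\ep^NH_N[q]$, where $\De_{-1}:=H$ is bounded. By the induction hypothesis and Cauchy's estimate, $\De_N$ and its $y$-derivatives are $O(\ep^N+e^{-ct})$ in $\cY^1$ for $|\Imag y|\leq\si_N$. The truncated series $H^N$ satisfies~\eqref{invariance} up to $O(\ep^{N+1})$ in~$\cY^0$. Since $\bj$ is linear, subtracting this from~\eqref{macro} gives
\begin{multline*}
\pd_t\De_N=\cF_0(q,H)-\cF_0(q,H^N)+\sum_{j=1}^2\ep^j\big(\cF_j[q,H]-\cF_j[q,H^N]\big)\\
+\ep\,DH^N[q]\,\Div_y\bj(0,\De_N)+O(\ep^{N+1})\,.
\end{multline*}
The terms with an explicit factor of $\ep$ are $O(\ep^{N+1}+e^{-ct})$. To the first difference we apply the mean value theorem and~\eqref{boundY}. We find that $\pd_t\De_N=L_{q_0(y)}\De_N+F$ with
\[
\|F\|_{\cY^0}\leq\big(C(\la+\nu)+C_N\ep\big)\|\De_N\|_{\cY^1}+C_N(\ep^{N+1}+e^{-ct})\,,
\]
where $C$ does not depend on~$N$. We now use Corollary~\ref{C.fixed} at each $y$, with $A=\ep^{N+1}$. The initial value of $\De_N$ is bounded, and the first term in the bound for $F$ can be absorbed if $\la+\nu$ is below a threshold independent of~$N$. This proves the estimate for $\De_N$, and the equation gives the one for $\pd_t\De_N$.
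\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
We fix $\la$ and $\nu$ small and take the metric $g$ of Section~\ref{S.convergence}. Item~(iv) is contained in Theorem~\ref{T.remainder}. The bounds for $y$-derivatives follow from Cauchy's estimate.

The proof of Theorem~\ref{T.nonlinear} and~\eqref{bound} show that $V$ and $z\phi$ differ from $V_{q_0}$ by $O(\la+\nu)$. As $V_{q_0}(Z)<0$, both are negative at $z=Z$. Since $g^{zz}=z^2e^{-2\be}V$, this hypersurface is spacelike. The future null normals $\pd_z$ and $\pd_t+U^i\pd_i-\frac12V\pd_z$ to the tori of constant $(t,z)$ have expansions $-d/z$ and $\frac d2\phi$. Both are negative at $z=Z$, which proves~(i).

By Theorem~\ref{T.remainder} with $N=0$,
\begin{equation}\label{almostEuler}
\pd_\tau q+\Div_y\bj(q,H_q)=O(\ep+e^{-c\tau/\ep})
\end{equation}
in every space $C^k(\TT^d)$. The left hand side is the Euler operator, and the integral in $\tau$ of the right hand side is $O(\ep)$. The functions $q$ and $\pd_\tau q$ are bounded in every $C^k(\TT^d)$. So along a sequence $\ep\to0$ the functions $q$ converge to a smooth solution $q^E$ of the Euler equations on $[0,\tau_0]$ with datum~$q_0$. These equations are symmetrizable hyperbolic~\cite{LU}. The energy estimate for the difference of two smooth solutions, with the source term in~\eqref{almostEuler}, then gives $q-q^E=O(\ep)$ in every Sobolev norm. Hence $H-H_{q^E}=O(\ep+e^{-c\tau/\ep})$ in $\cY^1$, and~(ii) follows from~\eqref{stress} and~\eqref{integral}.

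Finally, $T$ is close to $\Tid(q_0)$ by~\eqref{boundY}, so $\tilde P$ and $\tilde u$ are well defined. Theorem~\ref{T.remainder} with $N=1$ shows that both
\[
T-\Tid(q)-\ep T_1[q]\qquad\text{and}\qquad \ep\,\pd_{\tau,y}\big(T-\Tid(q)\big)
\]
are $O(\ep^2+e^{-c\tau/\ep})$. By the first bound and Corollary~\ref{C.viscosity}, $\pi(T)=-2\ep P^{d/n}\Sigma(u)$ up to an error of this size, where the time derivatives of $u$ are computed from the Euler equations. By the second bound and~\eqref{almostEuler}, we can replace $\ep P^{d/n}\Sigma(u)$ by $\ep\tilde P^{d/n}\Sigma(\tilde u)$ with the same error. This is~(iii).
\end{proof}

\appendix

\section{The Ricci tensor of a metric in Bondi form}\label{A.Ricci}

Write the metric as
\[
g=-e^{2\psi}(V\,dt^2+2\,dt\,dz)+G_{ij}(dx^i-U^idt)(dx^j-U^jdt)\,.
\]
The null second fundamental forms of the surfaces of constant $(t,z)$ are $\frac12G'$ and $\frac12\dot G$, where $\dot G:=\pd_tG+\cL_UG-\frac12VG'$. Let $\theta_-:=\frac12\tr_GG'$ and $\theta_+:=\frac12\tr_G\dot G$ be the expansions. The Raychaudhuri, Codazzi and Gauss equations of this foliation give
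\begin{align*}
R_{zz}&=-\theta_-'-\tfrac14|G'|_G^2+2\psi'\theta_-\,,\\
R_{zi}&=\tfrac12(\pd_z+\theta_-)(e^{-2\psi}GU')_i-(\pd_z-\theta_-)\pd_i\psi+\tfrac12(\Div_GG')_i-\pd_i\theta_-\,,\\
e^{2\psi}(R_{ij})&=(\dot G)'-\tfrac12\cL_{U'}G+\tfrac12(\theta_-\dot G+\theta_+G')-\tfrac12(G'G^{-1}\dot G+\dot GG^{-1}G')\\
&\qquad-\tfrac12e^{-2\psi}\,GU'\otimes GU'+e^{2\psi}\big(\Ric(G)-2\nabla^2\psi-2\nabla\psi\otimes\nabla\psi\big)\,.
\end{align*}
These standard identities have the same form in every dimension. They can be found in~\cite{MW} for $d=2$, and in~\cite{CY} for all $d$ with an affine radial coordinate.

For~\eqref{Bondi} we have $e^{2\psi}=z^{-2}e^{2\be}$ and $G=z^{-2}h$, so in the notation~\eqref{defs}
\[
G'=z^{-2}\Big(h'-\frac2zh\Big)\,,\qquad \dot G=z^{-2}(\Pi+\phi h)\,,\qquad \theta_-=-\frac dz\,,\qquad \theta_+=\frac d2\phi\,.
\]
Substituting, we obtain
\begin{align*}
E_{zz}&=-\frac{2d}z\be'-\frac14|h'|^2\,,\\
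2E_{zi}&=z^dQ_i'-2\pd_i\be'-\frac{2d}z\pd_i\be+\nabla^jh'_{ij}\,,\\
e^{2\be}(E_{ij})&=\Pi'-\frac d{2z}\Pi-\frac12(h'h^{-1}\Pi+\Pi h^{-1}h')+\frac d4\phi h'+\Big(\phi'-\frac dz\phi+\frac{ne^{2\be}}{z^2}\Big)h-\Theta\,.
\end{align*}
The first two lines give~\eqref{main1} and~\eqref{main2}. In the last line the first four terms add up to a traceless tensor, because $\tr\Pi=\tr h'=0$. Its trace and its traceless part therefore give~\eqref{main3} and~\eqref{main4}.

\begin{thebibliography}{99}

\bibitem{ACL} A. Adams, P. M. Chesler and H. Liu, Holographic turbulence, Phys. Rev. Lett. 112 (2014) 151602.

\bibitem{BR} G. Bernardi de Freitas and H. S. Reall, Algebraically special solutions in AdS/CFT, JHEP 06 (2014) 148.

\bibitem{BHMR} S. Bhattacharyya, V. E. Hubeny, S. Minwalla and M. Rangamani, Nonlinear fluid dynamics from gravity, JHEP 02 (2008) 045.

\bibitem{BLMMS} S. Bhattacharyya, R. Loganayagam, I. Mandal, S. Minwalla and A. Sharma, Conformal nonlinear fluid dynamics from gravity in arbitrary dimensions, JHEP 12 (2008) 116.

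\bibitem{Bondi} H. Bondi, M. G. J. van der Burg and A. W. K. Metzner, Gravitational waves in general relativity VII, Proc. Roy. Soc. London A 269 (1962) 21--52.

\bibitem{Caflisch} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980) 651--666.

\bibitem{CY} P. M. Chesler and L. G. Yaffe, Numerical solution of gravitational dynamics in asymptotically anti-de Sitter spacetimes, JHEP 07 (2014) 086.

\bibitem{dHSS} S. de Haro, K. Skenderis and S. N. Solodukhin, Holographic reconstruction of spacetime and renormalization in the AdS/CFT correspondence, Comm. Math. Phys. 217 (2001) 595--622.

\bibitem{DW} J. Dunn and C. Warnick, Stability of the toroidal AdS Schwarzschild solution in the Einstein--Klein--Gordon system, arXiv:1807.04986.

\bibitem{EK} A. Enciso and N. Kamran, Lorentzian Einstein metrics with prescribed conformal infinity, J. Differential Geom. 112 (2019) 505--554.

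\bibitem{FG} C. Fefferman and C. R. Graham, {\em The ambient metric}, Princeton University Press, Princeton, 2012.

\bibitem{Friedrich} H. Friedrich, Einstein equations and conformal structure: existence of anti-de Sitter-type space-times, J. Geom. Phys. 17 (1995) 125--184.

\bibitem{GHZ} T. Giannakopoulos, D. Hilditch and M. Zilh\~ao, Hyperbolicity of general relativity in Bondi-like gauges, Phys. Rev. D 102 (2020) 064035.

\bibitem{GL} C. R. Graham and J. M. Lee, Einstein metrics with prescribed conformal infinity on the ball, Adv. Math. 87 (1991) 186--225.

\bibitem{HY} M. Haack and A. Yarom, Nonlinear viscous hydrodynamics in various dimensions using AdS/CFT, JHEP 10 (2008) 063.

\bibitem{HJW} M. P. Heller, R. A. Janik and P. Witaszczyk, Hydrodynamic gradient expansion in gauge theory plasmas, Phys. Rev. Lett. 110 (2013) 211602.

\bibitem{HH} G. T. Horowitz and V. E. Hubeny, Quasinormal modes of AdS black holes and the approach to thermal equilibrium, Phys. Rev. D 62 (2000) 024027.

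\bibitem{HMR} V. E. Hubeny, S. Minwalla and M. Rangamani, The fluid/gravity correspondence, arXiv:1107.5780.

\bibitem{KM} C. Kehle and G. Moschidis, Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes, arXiv:2604.12118.

\bibitem{KI} H. Kodama and A. Ishibashi, A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions, Prog. Theor. Phys. 110 (2003) 701--722.

\bibitem{LU} P. G. LeFloch and S. Ukai, A symmetrization of the relativistic Euler equations in several spatial variables, Kinet. Relat. Models 2 (2009) 275--292.

\bibitem{MW} T. M\"adler and J. Winicour, Bondi--Sachs formalism, Scholarpedia 11 (2016) 33528.

\bibitem{Nishida} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation, Comm. Math. Phys. 61 (1978) 119--148.

\bibitem{Pazy} A. Pazy, {\em Semigroups of linear operators and applications to partial differential equations}, Springer, New York, 1983.

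\bibitem{PSS} G. Policastro, D. T. Son and A. O. Starinets, Shear viscosity of strongly coupled $N=4$ supersymmetric Yang--Mills plasma, Phys. Rev. Lett. 87 (2001) 081601.

\bibitem{Ruelle} D. Ruelle, Zeta-functions for expanding maps and Anosov flows, Invent. Math. 34 (1976) 231--242.

\bibitem{Sachs} R. K. Sachs, Gravitational waves in general relativity VIII, Proc. Roy. Soc. London A 270 (1962) 103--126.

\bibitem{UA} S. Ukai and K. Asano, The Euler limit and initial layer of the nonlinear Boltzmann equation, Hokkaido Math. J. 12 (1983) 311--332.

\bibitem{VR} M. Van Raamsdonk, Black hole dynamics from atmospheric science, JHEP 05 (2008) 106.

\bibitem{Walter} W. Walter, An elementary proof of the Cauchy--Kowalevsky theorem, Amer. Math. Monthly 92 (1985) 115--126.

\bibitem{Warnick} C. M. Warnick, On quasinormal modes of asymptotically anti-de Sitter black holes, Comm. Math. Phys. 333 (2015) 959--1035.

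\bibitem{WZ} X. Wu and L. Zhang, The null-timelike boundary problems of linear wave equations in asymptotically anti-de Sitter space, arXiv:1910.01929.

\end{thebibliography}

\end{document}
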